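# Overlapping Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** An identity for sums over the bases of a binary matrix, analogous to the overlapping-Pfaffian identity of Tanner and Knuth, yields a randomized algorithm that decides in time $2^k n^{O(1)}$ whether $k$ given elements of an $n$-element binary matroid lie on a common circuit. No polynomial algorithm seems to have been published even for $k=4$. We apply the method to disjoint connected subgraphs and to total unimodularity, then review earlier work.

## 0. Definitions

Let $A=(a_{ie})$ be an $r\times n$ matrix of rank $r$ over the two-element field, with columns indexed by a set $E$. We identify subsets of $E$ with vectors of 0s and 1s, so that a sum of subsets is their symmetric difference. A *cycle* is a subset $y$ with $Ay=0$. A *circuit* is a minimal nonempty cycle, and a *basis* is a set of $r$ independent columns. These are the circuits and bases of the *binary matroid* of $A$. Our problem is to decide whether some circuit contains a given set $T=\{e_1,\ldots,e_k\}$, where $k\ge1$.

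If $B$ is a basis and $e\notin B$, the set $B\cup\{e\}$ contains exactly one nonempty cycle. It is a circuit through $e$, which we call $C(B,e)$. Every circuit $C$ through $e$ arises in this way, since $C\setminus\{e\}$ extends to a basis. We put $C(B,e)=\emptyset$ when $e\in B$. Then

$$y=\sum_{e\in y}C(B,e)\qquad\text{for every cycle } y, \tag{0.0}$$

because the two sides differ by a cycle contained in $B$.

Let $G$ be the abelian group of order $2^k$ with generators $g_1,\ldots,g_k$ and relations $g_i^2=1$. A *labeling* is a map $\lambda$ from cycles to $G$ such that $\lambda(y+y')=\lambda(y)\lambda(y')$. The example to keep in mind is

$$\lambda_T(y)=\prod_{e_i\in y}g_i\,, \tag{0.1}$$

which records how $y$ meets $T$.

Let $K$ be a field of characteristic 2, and let $R$ be the group algebra of $G$ over $K$. The elements $t_i=1+g_i$ have square zero, and their $2^k$ squarefree products form a basis of $R$. The ideal $J$ that they generate contains $1+\gamma$ for every $\gamma\in G$, and $J^{k+1}=0$.

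Give each column a weight $x_e\in K$. Write $x^S=\prod_{e\in S}x_e$, and let $X$ be the diagonal matrix of weights. For every word $\alpha=d_1\ldots d_m$ over $E$ we define

$$f[\alpha]=\sum_B x^B\prod_{j=1}^m\bigl(1+\lambda(C(B,d_j))\bigr)\,, \tag{0.2}$$

summed over all bases. The order of the letters is immaterial, so a subset of $E$ can be used as a word. Since $f[\alpha]\in J^m$, we have $f[\alpha]=0$ when $m>k$.

Two cases are of special interest. For the empty word $\epsilon$, the Cauchy–Binet formula gives

$$f[\epsilon]=\sum_Bx^B=\det(AXA^\top)\,. \tag{0.3}$$

For a single letter $e$ and a group element $\gamma\ne1$, the coefficient of $\gamma$ in $f[e]$ is

$$P_{e,\gamma}(x)=\sum_{\substack{B:\ e\notin B\\ \lambda(C(B,e))=\gamma}}x^B\,. \tag{0.4}$$

The monomials here are distinct. Hence $P_{e,\gamma}$ is a nonzero polynomial if and only if some circuit through $e$ has label $\gamma$. We want to evaluate it without listing the bases.

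## 1. The basic identity

The product of two such sums does not change when a letter moves from one to the other:

$$f[\epsilon]\,f[e\alpha]=f[e]\,f[\alpha]\,,\qquad\text{for all letters } e \text{ and words }\alpha. \tag{1.0}$$

For example, suppose $A$ is a single row of 1s and $\lambda(y)=\prod_{e\in y}\gamma_e$, for some elements $\gamma_e\in G$. Let $\sigma=\sum x_b$ and $\tau=\sum x_b\gamma_b$. Then

$$f[\epsilon]=\sigma,\qquad f[e]=\sigma+\tau\gamma_e,\qquad f[ed]=\sigma+\tau(\gamma_e+\gamma_d)+\sigma\gamma_e\gamma_d\,,$$

and $f[\epsilon]f[ed]=f[e]f[d]$ holds because $\tau^2=\sigma^2$.

We will prove (1.0) by showing that both sides, regarded as functions of $\alpha$, obey two laws that determine them. Call a function $h$ from words to $R$ *balanced* if it ignores the order of letters, vanishes on words of length greater than $k$, and satisfies

$$\sum_{e\in E}a_{ie}\,x_e\,h[e\alpha]=0\,,\qquad\text{for every row } i; \tag{1.1}$$

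$$\sum_{F\subseteq y}h[F\alpha]=\lambda(y)\,h[\alpha]\,,\qquad\text{for every cycle } y. \tag{1.2}$$

Both conditions are required for all words $\alpha$.

*Step 1: $f$ satisfies* (1.1). The terms on the left correspond to pairs $(B,e)$, and they vanish unless $e\notin B$. Superimpose $B$ and $e$ to get a set $S=B\cup\{e\}$, and let $C$ be its unique circuit. The pairs that produce this same $S$ are the pairs $(S\setminus\{e\},e)$ with $e\in C$. Such a pair contributes

$$a_{ie}\,x^S\,\bigl(1+\lambda(C)\bigr)\prod_{j=1}^m\bigl(1+\lambda(C(S\setminus\{e\},d_j))\bigr)\,, \tag{1.3}$$

where $\alpha=d_1\ldots d_m$.

Now move $e$ to another place $e'$ on $C$. For every letter $d$, the cycle

$$C(S\setminus\{e\},d)+C(S\setminus\{e'\},d)$$

is contained in $S$. Indeed, both summands lie in $S\cup\{d\}$, and both contain $d$ if $d\notin S$. This cycle is therefore $\emptyset$ or $C$, so each label in the product (1.3) either stays the same or is multiplied by $\lambda(C)$.

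The change has no effect on (1.3), because $(1+\lambda(C))\,\lambda(C)=1+\lambda(C)$. Thus everything in (1.3) except $a_{ie}$ is independent of $e\in C$. Since $\sum_{e\in C}a_{ie}=0$, the terms belonging to $S$ cancel.

*Step 2: $f$ satisfies* (1.2). For each basis $B$, equation (0.0) gives

$$\sum_{F\subseteq y}\ \prod_{e\in F}\bigl(1+\lambda(C(B,e))\bigr)=\prod_{e\in y}\lambda(C(B,e))=\lambda(y)\,.$$

Multiply by the term of $f[\alpha]$ that belongs to $B$, and sum over $B$. Hence $f$ is balanced.

*Step 3: If $f[\epsilon]\neq0$, a balanced function with $h[\epsilon]=0$ is identically zero.* We first note that a vector $v\in K^E$ must vanish if

$$AXv=0\qquad\text{and}\qquad\sum_{e\in y}v_e=0\quad\text{for all cycles } y. \tag{1.4}$$

The cycles span the null space of $A$ over $K$, so the second condition says that $v=A^\top p$ for some $p$. The first condition then reads $AXA^\top p=0$, and (0.3) forces $p=0$. By taking coordinates, we get the same conclusion when the entries of $v$ lie in any vector space over $K$.

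Suppose that $h$ is not identically zero. Let $j\ge0$ be the largest integer such that all values of $h$ lie in $J^j$, where $J^0=R$. Choose a longest word whose value is not in $J^{j+1}$. This word is nonempty, so we can write it as $d\alpha$. Equation (1.2) says that

$$\sum_{e\in y}h[e\alpha]=\bigl(1+\lambda(y)\bigr)h[\alpha]+\sum_{F\subseteq y,\ |F|\ge2}h[F\alpha]\,.$$

The first term on the right is in $J^{j+1}$ because $1+\lambda(y)\in J$. The other terms are in $J^{j+1}$ because their words are longer than $d\alpha$. Together with (1.1), this shows that the residues $v_e=h[e\alpha]\bmod J^{j+1}$ satisfy (1.4). They must all vanish, contrary to the choice of $d\alpha$.

*Step 4: Conclusion.* Fix $e$. The function $\alpha\mapsto f[e\alpha]$ is balanced, because $f$ satisfies (1.1) and (1.2) for the words $e\alpha$ in particular. Linear combinations of balanced functions, with coefficients in $R$, are balanced. Therefore

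$$h[\alpha]=f[\epsilon]\,f[e\alpha]-f[e]\,f[\alpha]$$

is balanced, and $h[\epsilon]=0$. Step 3 proves (1.0) whenever $f[\epsilon]\ne0$. This includes the case of indeterminate weights, so (1.0) is a polynomial identity and holds for all weights.

## 2. Basic applications

Repeated use of (1.0) gives

$$f[\epsilon]^{m-1}\,f[d_1\ldots d_m]=f[d_1]\ldots f[d_m]\,. \tag{2.0}$$

The lowest-order part of this formula is classical. Take $\lambda=\lambda_T$, and let $\alpha$ consist of $k$ distinct letters outside $T$. Writing $A_S$ for the columns of $A$ in $S$, we find from the Cauchy–Binet formula that

$$f[\alpha]=t_1\ldots t_k\;x^T\,\det\begin{pmatrix}AXA^\top&A_\alpha\\ A_T^\top&0\end{pmatrix}.$$

In this case (2.0) becomes Sylvester's identity for bordered determinants, which is (3.17) in [11]. That case involves the $f[e]$ only modulo $J^2$. Our algorithm depends on their higher-order terms.

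Assume that $f[\epsilon]\ne0$, and put $\xi_e=f[e]/f[\epsilon]\in J$. Setting $\alpha=\epsilon$ in (1.1) and (1.2), and factoring each $f[F]$ by (2.0), we obtain

$$AX\xi=0\,,\qquad\qquad\prod_{e\in y}(1+\xi_e)=\lambda(y)\quad\text{for all cycles } y. \tag{2.1}$$

These are Kirchhoff's two laws for an electrical network, except that the voltage law has become multiplicative. The sum over bases has disappeared, and only $n$ unknown elements of $R$ remain.

The equations can be solved by iteration. Choose cycles $y_1,\ldots,y_{n-r}$ that span the space of cycles, and define

$$Q_j(\xi)=\prod_{e\in y_j}(1+\xi_e)-1-\sum_{e\in y_j}\xi_e\,.$$

Every monomial of $Q_j$ has degree at least 2. Start with $\xi^{(0)}=0$, and let $\xi^{(s+1)}$ be the solution of the linear system

$$AX\xi^{(s+1)}=0\,,\qquad\sum_{e\in y_j}\xi_e^{(s+1)}=1+\lambda(y_j)+Q_j(\xi^{(s)})\quad\text{for }1\le j\le n-r. \tag{2.2}$$

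The coefficients on the left form an $n\times n$ matrix over $K$. This matrix is the same in every round, and it is nonsingular by (1.4).

We claim that

$$\xi^{(s)}\equiv\xi\pmod{J^{s+1}}\,. \tag{2.3}$$

This is clear for $s=0$. If it holds for $s$, then all entries of $\xi^{(s)}$ and $\xi$ lie in $J$, so $Q_j(\xi^{(s)})\equiv Q_j(\xi)$ modulo $J^{s+2}$. By (2.1), the vector $\xi$ satisfies (2.2) with $Q_j(\xi)$ on the right. Subtracting the two systems proves (2.3) for $s+1$. Hence $\xi^{(k)}=\xi$.

It takes $O(n^3)$ operations in $K$ to compute $f[\epsilon]$ and to invert the matrix of (2.2). Each of the $k$ rounds takes $O(n^2)$ additions and multiplications in $R$. In the basis of squarefree products of the $t_i$, multiplication in $R$ is subset convolution, which needs $O(k^22^k)$ operations over any ring [4]. Conversion to the basis $G$ needs $O(k2^k)$ operations per element. Consequently, at any point where $f[\epsilon]\ne0$, all the values $P_{e,\gamma}(x)$ can be found with

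$$O(n^3+k^3\,2^k\,n^2) \tag{2.4}$$

operations in $K$.

## 3. Applications to circuits

We will use the Schwartz–Zippel lemma [16]: a nonzero polynomial of degree $d$ vanishes at a uniformly random point of $K^E$ with probability at most $d/|K|$.

**Theorem 1.** *There is a randomized algorithm that decides whether $k$ given elements of a binary matroid lie on a common circuit, using $O(n^3+k^32^kn^2)$ operations in a field with $O(n)$ elements. It always answers no if there is no such circuit, and otherwise it answers yes with probability at least $1/2$.*

**Proof.** Take $\lambda=\lambda_T$, $e=e_1$, and $\gamma=g_1\ldots g_k$. A circuit contains $T$ exactly when it passes through $e$ and has label $\gamma$. Thus the correct answer is yes if and only if $P_{e,\gamma}$ is a nonzero polynomial.

Let $K$ have characteristic 2 and $4n\le|K|<8n$, and choose the weights independently and uniformly in $K$. If $f[\epsilon]=0$, answer no. Otherwise compute $P_{e,\gamma}(x)$ as in Section 2, and answer yes if this value is nonzero.

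A yes is always correct. If a suitable circuit exists, $f[\epsilon]\,P_{e,\gamma}$ is a nonzero polynomial of degree $2r\le2n$, so it vanishes with probability at most $1/2$. ∎

The circuit itself can also be found. Run through the columns outside $T$, and delete each one if the test certifies that a circuit through $T$ survives without it. Discard any rows that become redundant. If each test is repeated $\lceil\log_22n\rceil$ times, then with probability at least $1/2$ no test errs. In that event the remaining columns form the desired circuit.

The proof used no special property of $\lambda_T$. For any labeling, given by its values on $y_1,\ldots,y_{n-r}$, and for any $\gamma\ne1$, the same algorithm decides whether some circuit through $e$ has label $\gamma$. For instance, we can ask for a circuit of odd length that contains $T$, at the price of one more generator.

## 4. Applications to graphs

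Let $H$ be a connected graph with $n$ edges. Let $U_0$ and $U_1$ be disjoint nonempty sets of vertices, with $k$ vertices altogether. We ask whether $H$ has two vertex-disjoint connected subgraphs, one containing $U_0$ and the other containing $U_1$. Leftover vertices can always be attached to one of the two. So it is equivalent to ask for a spanning forest of two trees, one containing $U_0$ and the other $U_1$.

**Theorem 2.** *The existence of such a forest can be decided in randomized time $2^kn^{O(1)}$. If the edges have integer costs between $0$ and $M\geq1$, the least cost of such a forest can be found in randomized time $2^k(nM)^{O(1)}$.*

**Proof.** Let the rows of $A$ be a basis for the cycle space of $H$. Then the cycles of $A$, in the sense of Section 0, are the edge cuts of $H$, and its bases are the complements of spanning trees. If $B$ is a basis and $e\notin B$, the complement of $B\cup\{e\}$ is a spanning forest of two trees, and $C(B,e)$ is the cut between them. Every spanning forest of two trees arises in this way, once for each edge $e$ of its cut.

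Fix $u_0\in U_0$, and take a generator $g_u$ for each of the other $k-1$ given vertices. Label each cut by the product of the $g_u$ over the given vertices that it separates from $u_0$. This is a labeling. Put $\gamma=\prod_{u\in U_1}g_u$. Then

$$x_e\,P_{e,\gamma}(x)=\sum_F x^{E\setminus F}\,, \tag{4.0}$$

summed over the forests $F$ of the desired kind whose two trees are joined by $e$. Section 2 evaluates (4.0) for all $e$ at once. The first assertion follows as in Theorem 1.

For the second assertion, replace each weight $x_d$ by $x_ds^{c_d}$, where $c_d$ is the cost of $d$. Both (4.0) and $f[\epsilon]$ become polynomials in $s$ of degree at most $nM$. Choose $x$ at random in a field of characteristic 2 with more than $2nM+4n$ elements.

If $f[\epsilon]\ne0$ at $s=1$, then $f[\epsilon]$ vanishes for at most $nM$ values of $s$. So we can evaluate (4.0) at $nM+1$ other values and interpolate. The largest degree in $s$, over all $e$, is at most the total cost of $H$ minus the least cost of a forest. Equality holds provided that one particular leading coefficient does not vanish at $x$. This coefficient is a nonzero polynomial of degree at most $n$, so both requirements on $x$ are met with probability at least $1/2$. ∎

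## 5. Applications to total unimodularity

A matrix $N$ with entries $0$ and $\pm1$ is *totally unimodular* if all its minors are $0$ or $\pm1$. By a theorem of Gomory [15, Theorem 19.3], this happens if and only if no minor is $\pm2$. The case $k\le3$ of our method gives a test that requires no decomposition of $N$.

**Theorem 3.** *Total unimodularity can be tested by a randomized algorithm that runs in polylogarithmic parallel time on polynomially many processors. It accepts every totally unimodular matrix, and it rejects every other matrix with probability at least $1/2$.*

**Proof.** Let $N$ have $r$ rows, and append an identity matrix to form the integer matrix $\hat A=(I\;N)=(\hat a_{ie})$. The $r\times r$ minors of $\hat A$ are the minors of $N$, up to sign. Hence $N$ is totally unimodular if and only if the polynomial

$$\Phi(x)=\sum\,\{\,x^S:\ |S|=r,\ \det\hat A_S\equiv2\ (\mathrm{mod}\ 4)\,\} \tag{5.0}$$

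is zero.

Let $A$ be $\hat A$ reduced modulo 2, and let $A^{(i)}$ be $A$ with row $i$ removed. Say that an $r$-element set $S$ is *$i$-spanning* if $A^{(i)}_S$ has rank $r-1$. Such a set contains a unique circuit $C_i(S)$ of $A^{(i)}$. For any set $z$ of columns, let $s_i(z)$ be the integer $\sum_{e\in z}\hat a_{ie}$. Let $\omega_i(z)$ be 1 if $s_i(z)\equiv2\pmod4$, and 0 otherwise. We claim that, in characteristic 2,

$$\Phi(x)=\sum_{i=1}^r\ \sum_{S\ i\text{-spanning}}\omega_i\bigl(C_i(S)\bigr)\,x^S\,. \tag{5.1}$$

Compare the coefficients of $x^S$. If $A_S$ has rank $r$, then $\det\hat A_S$ is odd. Each $s_i(C_i(S))$ is odd too, since $C_i(S)$ cannot be a cycle of $A$, so both coefficients are zero. If $A_S$ has rank at most $r-2$, then $\det\hat A_S$ is divisible by 4 and $S$ is never $i$-spanning. Again both coefficients are zero.

In the remaining case $A_S$ has rank $r-1$. There is a unique nonempty set $U$ of its rows that sum to zero, and a unique nonempty set $C$ of its columns that sum to zero. The set $S$ is $i$-spanning exactly when $i\in U$, and then $C_i(S)=C$. Every $s_i(C)$ is even. So the coefficient on the right of (5.1) is 1 exactly when

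$$\sigma=\sum_{i\in U}s_i(C)\equiv2\pmod4\,.$$

Pick $i\in U$ and $e\in C$. In $\hat A_S$, replace row $i$ by the sum of the rows in $U$, and then replace column $e$ by the sum of the columns in $C$. The determinant is unchanged. The new row and the new column have only even entries, and they meet in the entry $\sigma$, whose cofactor is odd. Every term of the determinant that avoids this entry has two even factors. Therefore $\det\hat A_S\equiv\sigma\pmod 4$, and (5.1) is proved.

Let $V_i$ be the set of columns where row $i$ of $\hat A$ is nonzero, and $V_i^-$ the set where it is negative. If $z$ contains $t$ elements of $V_i$ and $t^-$ elements of $V_i^-$, then $s_i(z)=t-2t^-$. Since $t/2\equiv\binom t2\pmod2$ for even $t$, we have

$$\omega_i(z)\equiv\Bigl(1+\sum_{e\in V_i}z_e\Bigr)\Bigl(\sum_{\{d,e\}\subseteq V_i}z_dz_e+\sum_{e\in V_i^-}z_e\Bigr)\pmod2\,. \tag{5.2}$$

Using $z_e^2=z_e$, expand this as a sum of monomials $\prod_{e\in T}z_e$ with $1\le|T|\le3$. Each monomial contributes to (5.1) the sum of $x^S$ over all $i$-spanning sets with $T\subseteq C_i(S)$. That sum is $x_eP_{e,\gamma}(x)$ for the matrix $A^{(i)}$ and the labeling $\lambda_T$, where $e$ is any element of $T$ and $\gamma=\lambda_T(T)$ is the product of the $|T|$ generators.

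Thus $\Phi$ is a sum of polynomially many quantities, each computed by at most three rounds of (2.2). Spanning cycles $y_j$ can be read off directly, because $A^{(i)}$ contains an identity matrix.

Choose $x$ at random in a field of characteristic 2 with between $2r^2$ and $4r^2$ elements. Reject if the $r$ determinants $\det(A^{(i)}XA^{(i)\top})$ and the value $\Phi(x)$ are all nonzero, and accept otherwise. If $N$ is not totally unimodular, the product of these polynomials is nonzero and has degree $r^2$. So we reject with probability at least $1/2$.

The computation has a bounded number of stages. Each consists of determinants, inverses, sums, and products, all of which take polylogarithmic parallel time [1]. ∎

## 6. A brief history of the problem

Whitney showed in 1935 that two elements of a matroid lie on a common circuit exactly when they belong to the same connected component [22]. Three elements are already much harder. Seymour settled that case for binary matroids in 1986, with a structure theorem in which graphic matroids appear as obstructions [18].

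For graphs, the problem is to find a cycle through $k$ given edges. It is NP-complete when $k$ is part of the input, and the disjoint-paths algorithm of Robertson and Seymour solves it for each fixed $k$ [14]. Björklund, Husfeldt, and Taslaman found a randomized algorithm with running time $2^kn^{O(1)}$ [5], and Wahlström recast it in terms of determinants [21]. These arguments cancel unwanted terms by reversing closed walks, an operation that is not available in a general binary matroid. Theorem 1 obtains the same dependence on $k$ without it.

Gavenčiak, Král', and Oum studied short circuits through two given elements of a regular matroid [8]. Fomin, Golovach, Lokshtanov, and Saurabh called the $k$-element problem *Spanning Circuit*. They proved it fixed-parameter tractable for regular matroids [7], using Seymour's decomposition theorem [17], and left the binary case open.

The question can also be phrased as a test for a rooted minor, so it falls within the scope of the matroid minors project of Geelen, Gerards, and Whittle [9]. To my knowledge the algorithmic part of that project has not appeared in full, and no polynomial algorithm for four elements of a binary matroid has been published. The existence question in Theorem 2 is covered by [14] for each fixed $k$, but I know of no earlier algorithm whose dependence on $k$ is singly exponential.

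Total unimodularity has been recognizable in polynomial time since Seymour's decomposition theorem [17], and Truemper gave a cubic algorithm [20]. Theorem 3 does not improve that sequential bound. What appears to be new is that the test is parallel and uses no structure theory. Björklund, Husfeldt, and Kaski [3], and Pant and Singh [13], have bypassed structure theory in a similar spirit, using characteristic 2 to find shortest even cycles and to recognize Pfaffian graphs.

The plan of Section 1 has parallels in Knuth [11]. He proved Tanner's identity [19] for $f[\alpha]f[\alpha\beta]$ by superimposing two matchings and cancelling the terms that have the same superposition. He then showed that the overlapping Pfaffians, suitably normalized, obey the same recurrence as ordinary ones. Step 1 is the corresponding cancellation for a basis and one more element, and Step 4 is the corresponding use of a common recurrence.

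Several ingredients are older or borrowed. Solving network equations by sums over trees goes back to Kirchhoff [10], and the determinantal case of (2.0) is closely related to the transfer-current theorem of Burton and Pemantle [6]. The group algebra of Section 0 was brought into parameterized algorithms by Koutis [12] and Williams [23].

All three theorems rely on randomness, and I do not know how to remove it. Nor does the proof extend to larger fields, since Step 1 needs a set with one circuit to contain only one nonzero cycle. Theorem 1 does not find a *shortest* circuit through $T$; that problem is NP-hard already for $k=1$, by the hardness of decoding binary linear codes [2]. The natural next questions are whether Theorem 1 has a deterministic version, and whether it holds for ternary matroids.

## References

[1] S. J. Berkowitz, "On computing the determinant in small parallel time using a small number of processors," *Information Processing Letters* **18** (1984), 147–150.

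[2] E. R. Berlekamp, R. J. McEliece, and H. C. A. van Tilborg, "On the inherent intractability of certain coding problems," *IEEE Transactions on Information Theory* **24** (1978), 384–386.

[3] A. Björklund, T. Husfeldt, and P. Kaski, "The shortest even cycle problem is tractable," *Proceedings of the 54th ACM Symposium on Theory of Computing* (2022), 117–130.

[4] A. Björklund, T. Husfeldt, P. Kaski, and M. Koivisto, "Fourier meets Möbius: fast subset convolution," *Proceedings of the 39th ACM Symposium on Theory of Computing* (2007), 67–74.

[5] A. Björklund, T. Husfeldt, and N. Taslaman, "Shortest cycle through specified elements," *Proceedings of the 23rd ACM–SIAM Symposium on Discrete Algorithms* (2012), 1747–1753.

[6] R. Burton and R. Pemantle, "Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances," *Annals of Probability* **21** (1993), 1329–1371.

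[7] F. V. Fomin, P. A. Golovach, D. Lokshtanov, and S. Saurabh, "Spanning circuits in regular matroids," *ACM Transactions on Algorithms* **15** (2019), Article 52.

[8] T. Gavenčiak, D. Král', and S. Oum, "Deciding first order properties of matroids," *Proceedings of the 39th International Colloquium on Automata, Languages, and Programming*, Part II (2012), 239–250.

[9] J. Geelen, B. Gerards, and G. Whittle, "Structure in minor-closed classes of matroids," in *Surveys in Combinatorics 2013* (Cambridge University Press, 2013), 327–362.

[10] G. Kirchhoff, "Ueber die Auflösung der Gleichungen, auf welche man bei der Untersuchung der linearen Vertheilung galvanischer Ströme geführt wird," *Annalen der Physik und Chemie* **72** (1847), 497–508.

[11] D. E. Knuth, "Overlapping Pfaffians," *Electronic Journal of Combinatorics* **3**(2) (1996), R5.

[12] I. Koutis, "Faster algebraic algorithms for path and packing problems," *Proceedings of the 35th International Colloquium on Automata, Languages, and Programming*, Part I (2008), 575–586.

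[13] P. Pant and R. Singh, "Pfaffian recognition is in coRP," arXiv:2610.29817 (2026).

[14] N. Robertson and P. D. Seymour, "Graph minors XIII: The disjoint paths problem," *Journal of Combinatorial Theory* **B63** (1995), 65–110.

[15] A. Schrijver, *Theory of Linear and Integer Programming* (Chichester: Wiley, 1986).

[16] J. T. Schwartz, "Fast probabilistic algorithms for verification of polynomial identities," *Journal of the ACM* **27** (1980), 701–717.

[17] P. D. Seymour, "Decomposition of regular matroids," *Journal of Combinatorial Theory* **B28** (1980), 305–359.

[18] P. D. Seymour, "Triples in matroid circuits," *European Journal of Combinatorics* **7** (1986), 177–185.

[19] H. W. Lloyd Tanner, "A theorem relating to Pfaffians," *Messenger of Mathematics* **8** (1878), 56–59.

[20] K. Truemper, "A decomposition theory for matroids V: Testing of matrix total unimodularity," *Journal of Combinatorial Theory* **B49** (1990), 241–281.

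[21] M. Wahlström, "Abusing the Tutte matrix: an algebraic instance compression for the $K$-set-cycle problem," *Proceedings of the 30th Symposium on Theoretical Aspects of Computer Science* (2013), 341–352.

[22] H. Whitney, "On the abstract properties of linear dependence," *American Journal of Mathematics* **57** (1935), 509–533.

[23] R. Williams, "Finding paths of length $k$ in $O^*(2^k)$ time," *Information Processing Letters* **109** (2009), 315–318.
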